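\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\title{Constant Independence Suffices for Cuckoo Hashing\\ and Two Choices with Linear Hash Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how much independence the two hash functions in cuckoo hashing and in two-choice load balancing must have. For $n$ keys, degree $O(\log n)$ has long been known to suffice, and it is an open question whether a constant degree does. We settle this question for linear hash classes over $\F_2$, which include all tabulation schemes with fixed derived characters. With any $4$-wise independent linear class, cuckoo hashing in two tables of size $(2+\eps)n$ fails with probability $O(1/n)$, and two choices give maximum load $\log\log n+O(1)$ with high probability. For cuckoo hashing, $4$ cannot be replaced by $3$. Without linearity, tables of size $(1+\eps)n$ suffice if one function is $8$-wise independent and the output bits of the other are drawn independently from $O(1/\eps)$-wise independent classes. The case of two arbitrary classes remains open. The proofs adapt the peeling method of Aum\"uller, Dietzfelbinger, and Woelfel to hash classes without auxiliary random components.
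\end{abstract}

\noindent\textbf{Key words.} Hashing, cuckoo hashing, limited independence, tabulation, load balancing

\smallskip
\noindent\textbf{AMS subject classifications.} 68P05, 68W20, 05C80

\section{Introduction}

We study the degree of independence needed by two basic hashing schemes. Let $S$ be a set of $n$ keys from a finite universe $U$, and let $h_1,h_2\colon U\to[m]$ be drawn independently from a hash class, where $m=\Theta(n)$. The bipartite multigraph $G(S,h_1,h_2)$ has two copies of $[m]$ as its vertices, called \emph{cells}, and an edge $(h_1(x),h_2(x))$ for each $x\in S$. Cuckoo hashing \cite{PR04} stores each key in one of its two cells, with at most one key per cell. This is possible if and only if no component has more edges than vertices \cite{DM03}, in which case $(h_1,h_2)$ is called \emph{suitable} for $S$. The two-choice rule \cite{ABKU99} puts each key in turn into the less loaded of its two cells. With fully random functions, its maximum load is $\log\log n+O(1)$.

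A class is \emph{$k$-wise independent} if the values of a random member on any $k$ distinct keys are independent and uniform. For several applications the required $k$ is known. For linear probing it is exactly $5$ \cite{PPR09,PT16}. For the two schemes above, the analyses of Pagh and Rodler \cite{PR04} and V\"ocking \cite{V03} work with $k=O(\log n)$. In the other direction, Dietzfelbinger and Schellbach \cite{DS09} showed that common universal classes can fail in cuckoo hashing, and Cohen and Kane \cite{CK09} showed that $5$-wise independence is not enough in general. Whether some constant $k$ is enough has remained open; see \cite{M09}.

Progress has instead come from the analysis of particular classes. Dietzfelbinger and Woelfel \cite{DW03} and Aum\"uller, Dietzfelbinger, and Woelfel \cite{ADW14,ADW16} combine simple functions with lookups in random tables. P\v{a}tra\c{s}cu and Thorup \cite{PT12} proved that cuckoo hashing with simple tabulation fails with probability $O(n^{-1/3})$, which is tight. Dahlgaard, Knudsen, Rotenberg, and Thorup \cite{DKRT16} treated simple tabulation with two choices. The class of Celis \emph{et al.} \cite{CRSW13}, whose description is short, was applied to two choices and to a variant of cuckoo hashing in \cite{RRW14,C19}. Each of these proofs relies on the inner structure of its class.

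Many classes in use are \emph{linear}: the hash value of $x$ is $A\varphi(x)$, where $\varphi$ is a fixed encoding of keys as bit vectors and $A$ is a uniformly random matrix over $\F_2$. Every scheme that derives characters from the key by a fixed rule and XORs the corresponding entries of random tables has this form \cite{KW12}. An example is the $4$-wise independent function $T_0[a]\oplus T_1[b]\oplus T_2[a+b]$ of Thorup and Zhang \cite{TZ12} for keys $(a,b)$. Another is obtained from the BCH encoding $\varphi(x)=(1,x,x^3)$. Without an encoding one gets plain linear hashing, whose expected maximum load was studied in \cite{ADMPT99} and recently shown to be optimal \cite{JKZ25,B26}. To our knowledge, no constant degree of independence was known to suffice for either of our two schemes, even for linear classes.

\paragraph{The Contribution.}
We show that a constant degree suffices for all linear classes, and for a much larger family of nonlinear ones.
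\begin{itemize}
\item For \emph{every} $4$-wise independent linear class, cuckoo hashing fails with probability $O(1/n)$ if $m\ge(2+\eps)n$, and with probability $n^{-\Omega(1)}$ if $m\ge(\sqrt2+\eps)n$ (Theorem~\ref{thm:cuckoo}). A $3$-wise independent linear class can fail with constant probability, however large the constant $m/n$ is (Proposition~\ref{prop:three}).
\item For the same classes, the two-choice rule has maximum load $\log\log n+O(1)$ with probability $1-(\log n)^{O(1)}/n$ (Theorem~\ref{thm:two}). With one choice the maximum load is $O(\log n/\log\log n)$ with probability $1-O(1/n)$. For general $4$-wise independent classes the latter load can be $\Omega(n^{1/4})$ \cite{KS15}.
\item Let $h_2$ come from an \emph{arbitrary} $8$-wise independent class, and let the output bits of $h_1$ be drawn independently from arbitrary $O(1/\eps)$-wise independent classes. Then cuckoo hashing fails with probability $O(1/n)$ already for $m\ge(1+\eps)n$ (Theorem~\ref{thm:digits}).
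\end{itemize}
These results do not answer the question for two arbitrary classes. In particular, they do not cover two polynomials of constant degree over a large field. They also do not shorten the known descriptions of hash functions.

\paragraph{The General Idea.}
We start from the method that Aum\"uller, Dietzfelbinger, and Woelfel \cite{ADW16} developed for their class $\mathcal Z$. They assign to each key set a \emph{deficiency}, which measures its distance from full randomness and changes by at most one when a key is removed. A harmful subgraph of large deficiency is peeled edge by edge until the deficiency reaches a fixed critical value. On what remains, the hash values can still be controlled. Since being critical is unlikely, a first moment calculation for fully random functions applies with a small extra factor. In $\mathcal Z$, this factor is a probability over certain auxiliary random functions.

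An arbitrary linear class has no such functions, and some key sets are dependent for every choice of the matrix. Our observation is that the small factor can come from counting instead. Let the deficiency be the number of collision constraints that are linearly implied by the others. Each implied constraint raises the probability of a subgraph by a factor of $m$. But under $4$-wise independence the sum $\varphi(x)+\varphi(y)$ determines $\{x,y\}$, so a given linear relation holds only for an $O(n^{-2})$ fraction of the key tuples. One relation thus yields a net factor of about $1/n$, and two relations yield about $1/n^2$. This is enough for a union bound over the graph, so we peel down to deficiency two. Larger deficiencies, where the count is no longer valid, never have to be examined. For nonlinear classes, Bessel's inequality replaces the count.

Counting dependent key tuples is also central to the analyses of simple tabulation \cite{PT12,DKRT16}, where the counts come from the positions of characters. Packing bounds of our kind were used for random matrices built from linear codes \cite{XX14}, and the orthogonality argument in Section~\ref{sec:digits} is the one behind the size bound for $k$-wise independent sample spaces \cite{ABI86}.

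\paragraph{Outline.}
Section~\ref{sec:setup} develops the framework. Sections~\ref{sec:cuckoo} and~\ref{sec:load} apply it to cuckoo hashing and to load balancing, and can be read in either order. Section~\ref{sec:digits} treats nonlinear classes and uses only the graph notions from Section~\ref{sec:setup}.

\section{Setup and Groundwork}\label{sec:setup}

Logarithms are to base $2$. Throughout, $m=\Theta(n)$ and $\lambda=n/m$. Constants in the $O$-notation may depend on the bounds for $\lambda$ and on parameters declared fixed, but not on the hash class or on $S$. A \emph{$t$-tuple} $\vec x=(x_1,\dots,x_t)$ is a sequence of $t$ distinct keys from $S$.

\subsection{Linear Hash Classes}

\begin{definition}
Let $m=2^w$, identify $[m]$ with $\F_2^w$, and fix a map $\varphi\colon U\to\F_2^D$. The \emph{linear class} defined by $\varphi$ consists of the functions $x\mapsto A\varphi(x)$, with $A\in\F_2^{w\times D}$ chosen uniformly. A \emph{dependency} is a nonempty set of keys whose images under $\varphi$ sum to zero.
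\end{definition}

The matrix $A$ maps linearly independent vectors to independent uniform values. So the class is $k$-wise independent if and only if every dependency has more than $k$ keys. Until the end of Section~\ref{sec:load}, and except in Proposition~\ref{prop:three}, $h_1$ and $h_2$ are drawn independently from one $4$-wise independent linear class.

We say that $C\subseteq\{1,\dots,t\}$ \emph{vanishes} on $\vec x$ if $\sum_{i\in C}\varphi(x_i)=0$. The next lemma is the only place where the degree of independence is used.

\begin{lemma}\label{lem:count}
Let $C$ and $C'$ be distinct nonempty subsets of $\{1,\dots,t\}$.
\begin{enumerate}
\item[(a)] There are at most $2n^{t-2}$ $t$-tuples on which $C$ vanishes.
\item[(b)] There are at most $4n^{t-4}$ $t$-tuples on which both $C$ and $C'$ vanish.
\end{enumerate}
\end{lemma}

\begin{proof}
Different two-element key sets have different sums, because otherwise their symmetric difference would be a dependency of size $2$ or $4$. In both parts we may assume that at least one tuple as described exists.

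Part (a): We have $|C|\ge5$. Choose two positions in $C$, and fix the keys in all other positions. This fixes the sum of the two remaining keys, and hence these keys up to their order.

Part (b): The set $C\mathbin{\triangle}C'$ vanishes as well, so it has at least five elements. By symmetry, assume $|C'\setminus C|\ge2$. Choose two positions in $C$ and two in $C'\setminus C$, and fix all other keys. The relation for $C$ does not involve the second pair, so it determines the first pair up to order. Then the relation for $C'$ determines the second pair up to order.
\end{proof}

\subsection{Shapes and Their Deficiency}

\begin{definition}
A \emph{shape} $H$ is a connected bipartite multigraph with a left side, a right side, and edges numbered $1,\dots,t$. It has $v_1$ left vertices and $v_2$ right vertices, and $v=v_1+v_2$. A $t$-tuple $\vec x$ is a \emph{copy} of $H$ if $h_1(x_i)=h_1(x_j)$ whenever edges $i$ and $j$ share a left vertex, and $h_2(x_i)=h_2(x_j)$ whenever they share a right vertex. We let $\mu(H)=n^tm^{v-2t}$.
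\end{definition}

In a copy, different vertices may correspond to the same cell. For fully random functions, the expected number of copies is at most $\mu(H)$.

Let $\EE_1(H)$ consist of the edge sets that have even degree at every left vertex, and define $\EE_2(H)$ likewise for the right side. These are vector spaces under symmetric difference, and $\dim\EE_i(H)=t-v_i$. Their intersection is the cycle space of $H$, which has dimension $t-v+1$. We write
\[
N(H)=|\EE_1(H)|+|\EE_2(H)|\qquad\text{and}\qquad \xi(H)=2N(H)\,m/n^2 .
\]

\begin{definition}
For a $t$-tuple $\vec x$, let $W_i$ be the subspace of those sets in $\EE_i(H)$ that vanish on $\vec x$. The \emph{deficiency} of $\vec x$ is $d(H,\vec x)=\dim W_1+\dim W_2$. The tuple is \emph{good} for $H$ if $d(H,\vec x)\le1$, and \emph{critical} if $d(H,\vec x)=2$.
\end{definition}

The deficiency does not depend on the choice of $h_1$ and $h_2$.

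\begin{lemma}\label{lem:def}
Let $H$ be a shape with $t$ edges, and let $\vec x$ be a $t$-tuple.
\begin{enumerate}
\item[(a)] The probability that $\vec x$ is a copy of $H$ is $m^{v-2t+d(H,\vec x)}$.
\item[(b)] Suppose that $t\ge2$ and that edge $t$ has an end of degree one. Let $H'$ and $\vec x\,'$ result from deleting this edge, this end, and the key $x_t$. Then $d(H,\vec x)-d(H',\vec x\,')\in\{0,1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a): The space $\EE_1(H)$ is spanned by the pairs of edges that share a left vertex. So the conditions on $h_1$ say that its matrix annihilates the image of $\EE_1(H)$ under $C\mapsto\sum_{i\in C}\varphi(x_i)$. This image has dimension $t-v_1-\dim W_1$, and the conditions hold with probability $m^{-(t-v_1-\dim W_1)}$. The same applies, independently, to $h_2$.

Part (b): Say the deleted end is on the left. No set in $\EE_1(H)$ contains edge $t$, so $W_1$ does not change. The new space $W_2$ consists of the sets in the old one that avoid edge $t$, which is a subspace of codimension at most one.
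\end{proof}

\subsection{Bounding the Failure Term for Trees}

\begin{lemma}\label{lem:tree}
Let the shape $T$ be a tree. The expected number of good copies of $T$ is at most $\mu(T)(1+\xi(T))$, and the expected number of critical copies is at most $\mu(T)\xi(T)^2$.
\end{lemma}

\begin{proof}
Let $N=N(T)$. There are at most $n^t$ tuples of deficiency $0$. On a tuple of deficiency $1$, some nonempty set in $\EE_1(T)\cup\EE_2(T)$ vanishes. By Lemma~\ref{lem:count}(a), there are at most $2Nn^{t-2}$ such tuples. The cycle space of a tree is trivial, so $W_1\cap W_2=\{\emptyset\}$. Hence on a tuple of deficiency $2$, two distinct nonempty sets in $\EE_1(T)\cup\EE_2(T)$ vanish. By Lemma~\ref{lem:count}(b), there are at most $2N^2n^{t-4}$ such tuples. Multiplying these counts by the probabilities in Lemma~\ref{lem:def}(a) gives the claim.
\end{proof}

A \emph{chain} is a sequence of trees $T_1,\dots,T_L$ such that $T_t$ has $t$ edges and $T_{t-1}$ results from $T_t$ by the deletion in Lemma~\ref{lem:def}(b). Chains take the place of the peelable graph properties of \cite{ADW16}. Let $\sigma(T)$ be the number of automorphisms of $T$ that preserve the two sides.

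\begin{proposition}\label{prop:chain}
For a chain $T_1,\dots,T_L$, let $B$ be the event that some $T_t$ has a copy that is not good. Then
\[
\Pr(B)\le\sum_{t=1}^{L}\frac{\mu(T_t)\,\xi(T_t)^2}{\sigma(T_t)}
\qquad\text{and}\qquad
\Pr(T_L\text{ has a copy})\le\Pr(B)+\frac{\mu(T_L)\,(1+\xi(T_L))}{\sigma(T_L)} .
\]
\end{proposition}

\begin{proof}
Take a copy of deficiency at least $2$, and delete its keys one by one from the end. Every prefix is a copy of the corresponding tree of the chain. The deficiency drops by at most one in each step, and it is $0$ for a single edge. So some prefix is a critical copy.

Automorphisms turn a copy into distinct copies of the same deficiency. Thus if $T_t$ has one critical copy, then it has at least $\sigma(T_t)$ of them, and the same holds for good copies. Both bounds now follow from Lemma~\ref{lem:tree} and Markov's inequality.
\end{proof}

\subsection{Paths and Obstructions}\label{sec:paths}

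There are two \emph{paths} with $t$ consecutively numbered edges, one starting on each side. For a path $P$, the dimension of $\EE_i(P)$ is the number of inner vertices on side $i$, which is at most $t/2$. Therefore
\begin{equation}\label{eq:path}
\mu(P)=m\lambda^t,\qquad N(P)\le2^{t/2+1},\qquad \xi(P)=O(2^{t/2}/n).
\end{equation}
An \emph{obstruction} is a shape obtained from a path by identifying each of its two ends with an inner vertex on the same side. There are at most $2t^2$ obstructions with $t$ edges. Each has $t-1$ vertices and maximum degree at most $4$, and its copies are also copies of the underlying path. The following fact is standard \cite{PR04,DM03}.

\begin{lemma}\label{lem:obs}
If $G(S,h_1,h_2)$ has a connected subgraph with $t$ edges and fewer than $t$ vertices, then some obstruction with at most $t$ edges has a copy.
\end{lemma}

\begin{proof}
A minimal connected subgraph with more edges than vertices consists of three paths between two vertices, or of two cycles joined by a path, possibly of length zero. In each case it has an Euler trail that begins and ends at vertices of degree at least three. The keys along this trail form the required copy.
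\end{proof}

Let $B_L$ be the event that some path with at most $L$ edges has a copy that is not good. Let $Q_L$ be the event that some obstruction with at most $L$ edges has a copy.

\begin{lemma}\label{lem:main}
For every $L\ge1$,
\[
\Pr(B_L)=O\Bigl(\frac1n\sum_{t\le L}(2\lambda)^t\Bigr)
\qquad\text{and}\qquad
\Pr(Q_L\setminus B_L)=O\Bigl(\sum_{t\le L}t^2\Bigl(\frac{\lambda^t}{n}+\frac{(2\lambda)^t}{n^2}\Bigr)\Bigr).
\]
\end{lemma}

\begin{proof}
The first bound is Proposition~\ref{prop:chain} for the two chains of paths, combined with \eqref{eq:path}.

For the second, let $H$ be an obstruction with $t\le L$ edges and underlying path $P$. We have $\EE_i(P)\subseteq\EE_i(H)$ for $i=1,2$, and the two codimensions add up to $2$. It follows that $N:=N(H)\le2^{t/2+3}$ and that $d(H,\vec x)\le d(P,\vec x)+2$. If $B_L$ does not occur, every copy of $H$ thus has deficiency at most $3$. We sort the tuples of deficiency at most $3$ by the nonempty sets in $W_1\cup W_2$, and count them with Lemma~\ref{lem:count}.

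\emph{Case 1:} There is no such set. The deficiency is $0$, and there are at most $n^t$ tuples.

\emph{Case 2:} There is exactly one, and it lies in only one of $W_1,W_2$. The deficiency is $1$, and there are at most $2Nn^{t-2}$ tuples.

\emph{Case 3:} There is exactly one, and it lies in $W_1\cap W_2$. The deficiency is $2$. The set is one of the three nonempty elements of the cycle space of $H$, so there are at most $6n^{t-2}$ tuples.

\emph{Case 4:} There are at least two. The deficiency is at most $3$, and there are at most $2N^2n^{t-4}$ tuples.

Since $\mu(H)=\lambda^t/m$, Lemma~\ref{lem:def}(a) bounds the expected number of copies of deficiency at most $3$ by
\[
\frac{\lambda^t}{m}\Bigl(1+\frac{2Nm}{n^2}+\frac{6m^2}{n^2}+\frac{2N^2m^3}{n^4}\Bigr)
=O\Bigl(\frac{\lambda^t}{n}\Bigl(1+\frac{2^t}{n}\Bigr)\Bigr).
\]
Summing over all obstructions gives the claim.
\end{proof}

Case 3 shows how little room there is. A relation that runs along a cycle helps both hash functions, and its gain of $m^2$ is just offset by the factor $n^{-2}$ from Lemma~\ref{lem:count}.

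\section{Applying the Framework to Cuckoo Hashing}\label{sec:cuckoo}

The insertion procedure of \cite{PR04} writes a new key into its first cell. If this evicts a key, that key moves to its other cell, and so on. We use two facts about this procedure from the analysis in \cite{PR04}. It terminates whenever $(h_1,h_2)$ is suitable for the keys present, including the new one. Moreover, if it makes $p$ moves and terminates, then some $p/3$ or more consecutively moved keys are distinct and begin with the new key. These keys form a copy of a path.

\begin{theorem}\label{thm:cuckoo}
Fix $\gamma>\sqrt2$ and let $m\ge\gamma n$. Draw $h_1$ and $h_2$ independently from any $4$-wise independent linear class. There is an event $F$ with
\[
\Pr(F)=\begin{cases}O(1/n)&\text{if }\gamma>2,\\ O(n^{1-2\log\gamma}\log n)&\text{if }\gamma\le2,\end{cases}
\]
such that the following holds when the keys of $S$ are inserted in any order.
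\begin{enumerate}
\item[(a)] Outside $F$, the pair $(h_1,h_2)$ is suitable for $S$, and every insertion makes $O(\log n)$ moves.
\item[(b)] The total number $X$ of moves, counted as zero on $F$, satisfies $\E(X)=O(n)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $L=\lceil2\log n\rceil$. By \eqref{eq:path}, $\xi(P)=O(1)$ for all paths $P$ with at most $L$ edges. Let $F$ be the event that $B_L$ or $Q_L$ occurs, or that a path with $L$ edges has a copy.

\emph{Bounding $\Pr(F)$.} By Lemmas~\ref{lem:tree} and~\ref{lem:main}, and since $\lambda\le1/\gamma$,
\[
\Pr(F)=O\Bigl(\frac1n\sum_{t\le L}(2/\gamma)^t+\frac1n+\frac{L^2}{n^2}\sum_{t\le L}(2/\gamma)^t+n\gamma^{-L}\Bigr).
\]
If $\gamma>2$, the sums are bounded and $\gamma^{-L}\le n^{-2}$, which gives $O(1/n)$. If $\gamma\le2$, each sum is $O(Ln^{2-2\log\gamma})$ and $\gamma^{-L}\le n^{-2\log\gamma}$, which gives the other bound.

\emph{Putting everything together.} Suppose that $F$ does not occur. No obstruction with at most $L$ edges has a copy. Neither does a larger one, since its first $L$ keys would be a copy of a path. By Lemma~\ref{lem:obs}, $(h_1,h_2)$ is suitable. All copies of paths have fewer than $L$ keys, so every insertion makes fewer than $3L$ moves. This proves (a).

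Prefixes of path copies are path copies. So an insertion with $p$ moves yields at least $p/3$ path copies that begin with the inserted key. Outside $F$ all of them are good. Lemma~\ref{lem:tree} gives $\E(X)=O\bigl(\sum_{t<L}m\lambda^t\bigr)=O(n)$.
\end{proof}

For example, the three-lookup function of Thorup and Zhang achieves failure probability $O(1/n)$, whereas simple tabulation achieves only $O(n^{-1/3})$. We next record the easy fact that the degree $4$ in the theorem is the smallest possible.

\begin{proposition}\label{prop:three}
Let $n=2^r\ge4$ and $m=2^an$ for an integer $a\ge0$. There are a $3$-wise independent linear class and a set $S$ of $n$ keys such that $(h_1,h_2)$ is unsuitable with probability at least $2^{-4a-10}$.
\end{proposition}

\begin{proof}
Take $S=U=\F_2^r$ and $\varphi(x)=(1,x)$. Dependencies have even size, and none has size two, so the class is $3$-wise independent. Its members are the affine maps, with a uniform $(r+a)\times r$ matrix as linear part. The first $r-2$ columns of this matrix are linearly independent with probability at least $1/2$. Given this, the last two lie in their span with probability $2^{-2a-4}$, and then the function takes only $n/4$ values. If this happens to both functions, only $n/2$ cells are available.
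\end{proof}

\section{Applying the Framework to Load Balancing}\label{sec:load}

In this section a cell may hold any number of keys. The keys arrive in a fixed order, and each goes to the less loaded of its two cells, with ties broken arbitrarily. The \emph{height} of a key is the load of its cell right after its arrival. We use the witness tree technique, in a form close to \cite{V03,SS00}.

\begin{theorem}\label{thm:two}
Draw $h_1$ and $h_2$ independently from any $4$-wise independent linear class with $m=\Theta(n)$. With probability $1-(\log n)^{O(1)}/n$, the two-choice rule has maximum load at most $\log\log n+O(1)$.
\end{theorem}

Fix constants $\Lambda\ge\max\{1,\lambda\}$ and $K$ with $K!\ge4(4\Lambda)^{K+1}$, and let $j=\lceil\log\log n\rceil+2$. The binomial tree $D_i$ has a root whose subtrees are $D_0,\dots,D_{i-1}$. It has $2^i$ nodes and depth $i$. A \emph{witness tree} is obtained from $D_{j-2}$ by attaching $K$ new leaves to every node. There are two witness trees, depending on the side of the root.

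\begin{lemma}\label{lem:witness}
If some cell receives $K+j$ keys, then $Q_{4j+2}$ occurs or a witness tree has a copy.
\end{lemma}

\begin{proof}
Let $u$ be such a cell. We map $D_j$ into $G(S,h_1,h_2)$, starting by mapping the root to $u$. Suppose that the root of a subtree $D_i$ has been mapped to a cell of load at least $K+i$. For $1\le a\le i$, map the edge leading to its subtree $D_{a-1}$ to the key of height $K+a$ in that cell. Map the root of $D_{a-1}$ to the other cell of this key. By the two-choice rule, that cell has load at least $K+a-1$, so the construction can continue.

Let $G'$ be the image, with each key directed away from the cell that stores it. Let $R$ be a directed breadth-first search tree of $G'$ rooted at $u$. It spans $G'$ and has depth at most $j$. Suppose that $G'$ has two edges outside $R$. Together with the paths in $R$ from $u$ to their ends, they form a connected graph with at most $4j+2$ edges and fewer vertices than edges. By Lemma~\ref{lem:obs}, $Q_{4j+2}$ occurs.

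Otherwise at most one edge $e$ lies outside $R$. Consider the keys of heights $K+j$ and $K+j-1$ in $u$. At least one of them belongs to $R$ and leads to a branch of $R$ that does not contain the tail of $e$. All edges of $G'$ that leave cells of this branch belong to $R$. The subtree of $D_j$ below the chosen key contains $D_{j-2}$, and it is mapped into the branch. Different directed walks in $R$ from one cell end in different cells, so the nodes of this $D_{j-2}$ are mapped to distinct cells. For each of these cells, add its keys of heights $1,\dots,K$. Any two of the keys used differ in their cell or in their height. They form a copy of a witness tree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
By Lemma~\ref{lem:main} with $L=4j+2=O(\log\log n)$, we have $\Pr(Q_L)=(\log n)^{O(1)}/n$. It remains to show that a witness tree has a copy with probability $O(1/n)$.

List the nodes of $D_{j-2}$ with parents before children. For each node in turn, number first the edge to its parent, if there is one, and then the edges to its $K$ new leaves. The prefixes of this numbering form a chain. Suppose that a prefix $T_t$ contains $a$ nodes of $D_{j-2}$. Then $t\le(K+1)a$, and at least $a-1$ of the nodes have all their leaves, so $\sigma(T_t)\ge(K!)^{a-1}$. Each value of $a$ belongs to at most $K+1$ prefixes. For a tree with $t$ edges, $\mu=m\lambda^t$ and $N\le2^t$, so $\xi=O(2^t/n)$. The first bound of Proposition~\ref{prop:chain} becomes
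\[
\Pr(B)=O\Bigl(\frac1n\sum_{a\ge1}\frac{(4\Lambda)^{(K+1)a}}{(K!)^{a-1}}\Bigr)=O\Bigl(\frac1n\sum_{a\ge1}4^{-a}\Bigr)=O(1/n).
\]
For the whole witness tree we have $a=2^{j-2}\ge\log n$. The same estimates bound the remaining term in Proposition~\ref{prop:chain} by $O(n4^{-a})=O(1/n)$.
\end{proof}

The framework also covers a single choice.

\begin{corollary}
For a $4$-wise independent linear class with $m=\Theta(n)$, the probability that $h_1$ maps $t$ keys of $S$ to a common cell is $O\bigl(1/n+(n+2^t)\lambda^t/t!\bigr)$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:chain} to the chain of stars with a left center. The star with $i$ edges has $\sigma=i!$, $\mu=m\lambda^i$, and $\xi=O(2^i/n)$. Hence $\Pr(B)=O\bigl(n^{-1}\sum_i(4\lambda)^i/i!\bigr)=O(1/n)$.
\end{proof}

\section{A Generalization to Nonlinear Classes}\label{sec:digits}

The output bits of a linear class are independent of each other, since they come from different rows of the matrix. We now show that this property alone makes a constant degree of independence sufficient, and that only one of the two functions needs to have it.

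\begin{definition}
Let $m=q_1\cdots q_w$ with $2\le q_j\le q\le m$, and identify $[m]$ with $\mathbb Z_{q_1}\times\dots\times\mathbb Z_{q_w}$. A random function $h=(f_1,\dots,f_w)$ is \emph{$(q,k)$-digitwise} if the functions $f_j\colon U\to\mathbb Z_{q_j}$ are drawn independently of each other, each from some $k$-wise independent class.
\end{definition}

\begin{theorem}\label{thm:digits}
Fix $0<\eps\le1$ and let $m\ge(1+\eps)n$. Let $h_1$ be $(q,k)$-digitwise with $k\ge156\,\eps^{-1}\log q$. Let $h_2$ be drawn, independently of $h_1$, from any $8$-wise independent class. Then $(h_1,h_2)$ is suitable for $S$ with probability $1-O(1/n)$.
\end{theorem}

For $q=2$ both degrees are constant. At the other extreme, $q=m$, the function $h_1$ is an arbitrary $O(\log n)$-wise independent function. That one such function is enough was already observed by Cohen and Kane \cite{CK09}.

For the proof, assume that $n$ is large and set
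\[
L=\Bigl\lceil\frac{4\log n}{\log(1+\eps)}\Bigr\rceil,\qquad
s=\Bigl\lceil\frac{6L\log q}{\log n}\Bigr\rceil+8,\qquad
\delta=\frac{q^{-L}}{w}.
\]
Since $\log(1+\eps)\ge\eps$, we have $L\le5\eps^{-1}\log n$ and $s\le39\eps^{-1}\log q$. In particular, $4s\le k$ and $s=O(\log n)$. Also $w\le\log m$.

\subsection{A Fourier Version of Good Tuples}

Let $\omega_j=\exp(2\pi\mathrm i/q_j)$. For a $t$-tuple $\vec x$ with $t\le L$ and for $a\in\mathbb Z_{q_j}^t$, let
\[
\beta_j(a,\vec x)=\E\bigl(\omega_j^{\,a_1f_j(x_1)+\dots+a_tf_j(x_t)}\bigr).
\]
In this section, $\vec x$ is called \emph{good} if $|\beta_j(a,\vec x)|\le\delta$ for all $j$ and all $a\ne0$. Goodness is a property of the tuple alone. If $a$ has between $1$ and $4s$ nonzero entries, then $\beta_j(a,\vec x)=0$. So single keys are good.

\begin{lemma}\label{lem:fourier}
\begin{enumerate}
\item[(a)] If $\vec x$ is good, then every event determined by the values of $h_1$ on $\vec x$ is at most $e$ times as likely as for a fully random function.
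\item[(b)] Fix $j$, $a$, and a set $I$ of at most $2s$ positions in the support of $a$. Fix the keys in the other positions of the support. Then at most $(2s)!\,\delta^{-2}$ choices of keys for the positions in $I$ give $|\beta_j(a,\vec x)|>\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a): By Fourier inversion, $f_j$ takes any given values on $\vec x$ with probability at most $q_j^{-t}(1+q^L\delta)=q_j^{-t}(1+1/w)$. The product over the $w$ independent digits is at most $e\,m^{-t}$.

Part (b): For a choice $y=(y_i)_{i\in I}$ of distinct keys, let $\chi_y=\prod_{i\in I}\omega_j^{a_if_j(y_i)}$. Then $\beta_j(a,\vec x)=\E(\psi\chi_y)$, where $\psi$ is a random variable of modulus one that does not depend on $y$. Fix a total order on $U$, and split the choices into at most $(2s)!$ groups according to the relative order of their keys. For two different choices $y,y'$ in one group, some key occurs in $y$ but not in $y'$, and its coefficient is nonzero. At most $4s\le k$ keys occur in $y$ and $y'$ together, so $\E(\chi_y\overline{\chi_{y'}})=0$. Thus the variables $\chi_y$ of one group are orthonormal. Bessel's inequality gives $\sum_y|\E(\psi\chi_y)|^2\le1$ within the group, so at most $\delta^{-2}$ of its members have $|\E(\psi\chi_y)|>\delta$.
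\end{proof}

From $h_2$ we need very little. Let $Z_r$ be the number of $r$-tuples on which $h_2$ is constant, so that $Z_1=n$.

\begin{lemma}\label{lem:Z}
With probability $1-O(1/n)$, we have $Z_r\le n$ for $r=2,3,4$.
\end{lemma}

\begin{proof}
We have $\E(Z_r)\le n\lambda^{r-1}\le n/(1+\eps)$. By $8$-wise independence, the events that $h_2$ is constant on each of two $r$-tuples are independent if the tuples share at most one key. For $i\ge2$ there are $O(n^{2r-i})$ pairs of tuples that share exactly $i$ keys, and for each pair both events occur with probability $m^{-(2r-i-1)}$. So $Z_r$ has variance $O(n)$, and Chebyshev's inequality applies.
\end{proof}

\subsection{Application to Cuckoo Hashing}

\begin{proof}[Proof of Theorem~\ref{thm:digits}]
Fix $h_2$ as in Lemma~\ref{lem:Z}. Since $Z_4\le n$, it maps at most $n^{1/4}+3\le n^{1/3}$ keys to any cell. Let $H$ be a path or an obstruction with $t\le L$ edges. Call a $t$-tuple \emph{consistent} with $H$ if it satisfies the conditions that $H$ imposes on $h_2$. The keys at a right vertex of degree $r\le4$ can be chosen in $Z_r\le n$ ways. So there are at most $n^{v_2}$ consistent tuples.

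\emph{Bounding the good copies.} By Lemma~\ref{lem:fourier}(a), the expected number of good copies of $H$ is at most
\[
e\,n^{v_2}m^{v_1-t}=e\,\lambda^{v_2}m^{v-t}.
\]
A path has $v-t=1$ and $v_2\ge t/2$. So a path with $L$ edges has a good copy with probability $O(m\lambda^{L/2})=O(1/n)$. An obstruction has $v-t=-1$ and $v_2\ge t/2-2$. So some obstruction with at most $L$ edges has a good copy with probability $O\bigl(m^{-1}\sum_tt^2(1+\eps)^{-t/2}\bigr)=O(1/n)$.

\emph{Bounding the failure term.} Suppose that a path with at most $L$ edges has a copy that is not good. Peel it down to its shortest prefix that is not good. This prefix is a copy $\vec x$ of a path $P$ with $t\ge2$ edges, and $(x_1,\dots,x_{t-1})$ is good. Deleting the last edge removes at most one condition on $h_1$. Hence, by Lemma~\ref{lem:fourier}(a), a fixed consistent tuple of this kind is a copy of $P$ with probability at most $e\,m^{v_1-t+1}=e\,m^{2-v_2}$.

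We count the tuples that are consistent with $P$ and not good. Fix $j$ and $a\neq0$ that can witness this. The support of $a$ has more than $4s$ positions, so it meets at least $s$ right vertices of $P$. Select $s$ of these vertices, and let $I$ consist of the positions of the support at the selected vertices. Then $|I|\le2s$. The keys at the other right vertices can be chosen in at most $n^{v_2-s}$ ways. By Lemma~\ref{lem:fourier}(b), this leaves at most $(2s)!\,\delta^{-2}$ choices for the keys in $I$. At most $s$ positions remain. Each of them shares its $h_2$-value with a key in $I$, and so has at most $n^{1/3}$ choices.

For large $n$ we have $(2s)!\le(2s)^{2s}\le n^{s/6}$. Summing over the at most $wq^L$ pairs $(j,a)$, the number of tuples is at most
\[
wq^L\,\delta^{-2}\,n^{v_2-s+s/6+s/3}=w^3q^{3L}\,n^{v_2-s/2}\le w^3n^{v_2-4},
\]
by the choice of $s$. There are $2L$ paths. So some path with at most $L$ edges has a copy that is not good with probability $O(Lw^3m^2n^{-4})=O(1/n)$.

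\emph{Putting everything together.} If $(h_1,h_2)$ is unsuitable, then some obstruction has a copy, by Lemma~\ref{lem:obs}. If the obstruction has more than $L$ edges, keep only the first $L$ keys. In either case we obtain a copy of a path with at most $L$ edges. Either this tuple is not good, or it is a good copy of a path with $L$ edges or of an obstruction. Each of these events has probability $O(1/n)$.
\end{proof}

\section{Conclusion and Open Questions}

For linear hash classes and tables of size at least $(\sqrt2+\eps)n$, the degree of independence that guarantees a vanishing failure probability in cuckoo hashing is exactly four. The same degree gives the optimal maximum load, up to an additive constant, for the two-choice rule. The proofs show that peeling to a critical subgraph does not need a specially designed class. It is enough that critical key tuples are rare, and independence of the output bits guarantees this.

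The main open case is that of two arbitrary classes of constant independence. Our method needs a function that is close to fully random on most tuples of $\Theta(\log n)$ keys, and this is impossible with a description of $O(\log n)$ bits. We also do not know whether one fixed degree of independence serves linear classes for every table size $(1+\eps)n$, or whether the dependence on $\eps$ in Theorem~\ref{thm:digits} is necessary.

\end{document}
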